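\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Finiteness of four-body balanced configurations]{Finiteness of balanced configurations of four bodies in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For any four positive masses and any positive semidefinite matrix $S$, the Newtonian four-body problem has only finitely many $S$-balanced configurations up to congruence. Hence, in a Euclidean space of any dimension, four bodies have finitely many shapes of relative equilibria with a prescribed angular velocity. This extends the theorem of Hampton and Moeckel to all dimensions and proves a conjecture of Wang and Zhao without its genericity assumption. The proof studies the zeros and poles of the mutual distances on a compact Riemann surface along which the potential is a positive constant.
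\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

Consider $n$ point masses $m_1,\ldots,m_n>0$ in $\R^d$ that attract one another according to Newton's law. In suitable units, their positions satisfy
\[
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{r_{ij}^3},\qquad r_{ij}=|q_i-q_j|>0 .
\]
We keep the center of mass at the origin. For a skew-symmetric matrix $\Omega$, the uniform rotation $q_i(t)=e^{t\Omega}q_i$ is a solution precisely when
\begin{equation}\label{eq:balanced}
\sum_{j\ne i}m_j\frac{q_i-q_j}{r_{ij}^3}=Sq_i,\qquad i=1,\ldots,n,
\end{equation}
holds with $S=-\Omega^2$. Such a solution is a \emph{relative equilibrium} with angular velocity $\Omega$. Albouy and Chenciner \cite{AC} showed that every solution with constant mutual distances is of this form.

Let $S$ be any positive semidefinite symmetric matrix. Following Moeckel \cite{MoeLect}, we call a collision-free solution of \eqref{eq:balanced} an \emph{$S$-balanced configuration}. The usual definition allows a positive multiplier in front of $S$; we have removed it by a dilation. When $S$ is scalar, \eqref{eq:balanced} is the equation of central configurations. These account for all relative equilibria in $\R^2$ and $\R^3$. From dimension four on, a rotation may have several frequencies, and noncentral configurations occur. Equation \eqref{eq:balanced} also arises in the study of planar central configurations with a cluster of small masses \cite{Moe97}.

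The group $O(S)$ of orthogonal matrices commuting with $S$ acts on the solutions of \eqref{eq:balanced}. The finiteness problem is to decide whether there are only finitely many orbits for given masses and given $S$. For $d=2$ and scalar $S$, this is Smale's sixth problem \cite{Smale}.

Moulton \cite{Moulton} found exactly one collinear central configuration for each ordering of the bodies. Hampton and Moeckel \cite{HM} proved that any four positive masses have finitely many planar central configurations up to similarity. Albouy and Kaloshin \cite{AK} gave a second proof and treated five bodies outside a set of masses of codimension two. Recent preprints cover all positive masses for five planar bodies \cite{CT,LL1,Tomar}, for five spatial bodies \cite{LL2}, and for six planar bodies \cite{Six}.

Much less is known when $S$ is not scalar. Balanced triangles are described in \cite{AC}, and Chenciner \cite{Chenciner} studied spatial balanced configurations near a central one. Lower bounds from Morse theory were obtained by Moeckel \cite{MoeLect} and by Asselle and Portaluri \cite{AP}. On finiteness for four bodies, the closest result is the following.

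\begin{theorem}[{Wang--Zhao \cite[Theorem~1.1]{WZ}}]\label{thm:WZ}
For any four positive masses there is $\eta_0\in(0,1)$ such that, for $0<\eta<\eta_0$ and $S=\diag(1+\eta,1-\eta)$, there are finitely many $S$-balanced configurations in the plane.
\end{theorem}

The restriction on $\eta$ comes from singular diagrams that impose no condition on the masses and that are not eliminated in \cite{WZ}. Wang and Zhao conjectured that finiteness holds on the range $0<\eta<1$ for a generic choice of positive masses. We prove this for all positive masses and all $\eta$, and we also treat configurations that are not planar.

\begin{theorem}[Main theorem]\label{thm:main}
Let $m_1,\ldots,m_4>0$, let $d\ge1$, and let $S$ be a positive semidefinite symmetric $d\times d$ matrix. The $S$-balanced configurations of these four masses form finitely many $O(S)$-orbits. In particular, for every skew-symmetric $\Omega$, the four-body relative equilibria in $\R^d$ with angular velocity $\Omega$ have finitely many configurations up to congruence.
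\end{theorem}

For collinear and planar central configurations we quote \cite{Moulton} and \cite{HM}. Two cases remain: planar configurations with two distinct eigenvalues of $S$, and configurations of affine dimension three. In either case an infinite set of solutions would produce a compact Riemann surface on which the mutual distances are meromorphic and the potential is a positive constant. We examine the points at which a distance vanishes or diverges.

At a zero of some distance, the leading terms of the force matrix and the inertia matrix commute. This prevents the shortest distances from forming a quadrilateral (Section~\ref{sec:3}), so three bodies must collapse together. In dimension three, an expansion of the commutation relation forces a certain triangle attached to the masses to have its vertices among those of a regular pentagon or heptagon. Both possibilities fail (Section~\ref{sec:4}). In the plane, a collapsing triple must satisfy a mass relation (Section~\ref{sec:5}), and at a pole the four bodies must form a chain that satisfies a second one (Section~\ref{sec:6}). Comparing zeros with poles makes two ratios of distances constant, and the values of these constants are inconsistent (Section~\ref{sec:7}). Section~\ref{sec:8} concludes and gives a bound independent of the masses. None of these arguments uses a computer.

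Following a complex family to its singular limits, the constancy of the potential, and the use of products of distances to separate limits are ideas of Albouy and Kaloshin \cite{AK}. They were adapted to planar balanced configurations in \cite{WZ}. The commutation relation is due to Albouy and Chenciner \cite{AC}. Liu and Liu use the value of the potential at a real point to exclude limits, and they cancel the real and imaginary parts of the long-range terms separately \cite{LL1}; we do both. We work with zeros and poles on a compact curve as they do in \cite{LL2}.

\section{Basic setup}\label{sec:2}

From now on $n=4$. Write $u_{ij}=u_i-u_j$ for a vector $u$, and put
\[
\begin{gathered}
s_{ij}=r_{ij}^2,\qquad \delta_{ij}=r_{ij}^{-3},\qquad U=\sum_{i<j}\frac{m_im_j}{r_{ij}},\\
M=m_1+m_2+m_3+m_4,\qquad M_3=m_1+m_2+m_3 .
\end{gathered}
\]
Whenever the bodies are relabeled, $M_3$ refers to the new labels.

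\subsection{The force and inertia matrices}\label{sec:2.1}

Let
\[
\D=\Bigl\{u\in\C^4:\sum_im_iu_i=0\Bigr\},\qquad \langle u,v\rangle=\sum_im_iu_iv_i .
\]
This form is complex bilinear, and it is positive definite on real vectors. We write $u\otimes v$ for the map $x\mapsto\langle v,x\rangle u$. For families $a=(a_{ij})$ and $s=(s_{ij})$ indexed by the six unordered pairs, define symmetric endomorphisms of $\D$ by
\begin{equation}\label{eq:AB}
\langle u,\mathcal A(a)v\rangle=\sum_{i<j}m_im_ja_{ij}u_{ij}v_{ij},\qquad
\langle u,\mathcal B(s)v\rangle=-\frac12\sum_{i\ne j}m_im_js_{ij}u_iv_j .
\end{equation}
Thus $(\mathcal A(a)u)_i=\sum_{j\ne i}m_ja_{ij}u_{ij}$. For $u,v\in\D$, direct substitution gives
\begin{equation}\label{eq:dictionary}
\mathcal A\bigl(-u_iv_j-v_iu_j\bigr)=u\otimes v+v\otimes u=\mathcal B\bigl(2u_{ij}v_{ij}\bigr).
\end{equation}
Hence $\mathcal A$ and $\mathcal B$ are linear isomorphisms from $\C^6$ onto the symmetric endomorphisms of $\D$. For a configuration, set
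\[
A=\mathcal A(\delta),\qquad B=\mathcal B(s).
\]
Let $x^1,\ldots,x^d\in\D$ be its coordinate vectors in an orthonormal eigenbasis of $S$, with eigenvalues $\sigma_1,\ldots,\sigma_d$. Then $B=\sum_kx^k\otimes x^k$ and $U=\tr AB$, and \eqref{eq:balanced} reads
\begin{equation}\label{eq:eigen}
Ax^k=\sigma_kx^k,\qquad k=1,\ldots,d .
\end{equation}
In particular $AB=BA$.

\begin{lemma}[Reduction of the dimension]\label{lem:reduction}
Let $q$ be $S$-balanced. There is an orthonormal eigenbasis of $S$ in which the nonzero coordinate vectors of $q$ are linearly independent. There are at most three of them, and the corresponding eigenvalues are positive. Moreover, the mutual distances determine $q$ up to $O(S)$.
\end{lemma}
\begin{proof}
In each eigenspace of $S$, choose an orthonormal basis adapted to the span of the projected positions. The nonzero coordinate vectors of that eigenspace are then independent. By \eqref{eq:eigen}, those of different eigenspaces lie in different eigenspaces of $A$. The first two assertions follow, since $\dim\D=3$ and $A$ is positive definite.

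The distances determine $A$ and $B$. The product of $B$ with the spectral projection of $A$ for $\sigma$ is $\sum_{\sigma_k=\sigma}x^k\otimes x^k$. It gives the Gram matrix of the projection of $q$ to the $\sigma$-eigenspace of $S$, and so determines that projection up to an orthogonal map.
\end{proof}

\subsection{Families and asymptotic conventions}\label{sec:2.2}

A Nash arc is a real-analytic semialgebraic map from an open interval.

\begin{definition}\label{def:family}
A \emph{family} is a Nash arc of $S$-balanced configurations along which some distance is not constant. It is \emph{planar} if $d=2$, $S=\diag(1+\eta,1-\eta)$ with $0<\eta<1$, and all its configurations have affine dimension two. It is \emph{spatial} if $d=3$, $S$ is positive definite and diagonal, and all its configurations have affine dimension three.
\end{definition}

Fix a planar or spatial family. Its coordinates and distances are algebraic functions of the parameter. They generate a field of transcendence degree one over $\C$, which is the field of meromorphic functions of a compact connected Riemann surface $X$. Every polynomial identity valid along the arc is valid on $X$, and no $r_{ij}$ vanishes identically. A nonconstant meromorphic function on $X$ has both a zero and a pole.

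All estimates below are made at a fixed point $P\in X$. We write $f\preceq g$ for $f=O(g)$ and $f\prec g$ for $f=o(g)$. The notation $f\approx g$ means that $f$ and $g$ have the same order, and $f\sim g$ means that $f/g\to1$. Any two meromorphic germs are comparable. The order of a vector or matrix is that of its largest entry.

\begin{lemma}[Constancy of the potential]\label{lem:constant}
On $X$, the function $U$ equals a constant $U_0>0$. There is no point of $X$ at which all six distances vanish.
\end{lemma}
\begin{proof}
The solutions of \eqref{eq:balanced} are the critical points of $U+\frac12\sum_im_i\,q_i\cdot Sq_i$, so this function is constant along the arc. By \eqref{eq:eigen} it equals $\frac32U$ there. For central configurations this is \cite[Lemma~2]{AK}.

Let $\Pi$ be the minimal polynomial of $S$. The identities $AB=BA$ and $\Pi(A)B=0$ hold on $X$. At a point where $A$ and $B$ are finite, triangularize them simultaneously, with diagonal entries $\alpha_k$ and $\beta_k$. Then $\Pi(\alpha_k)\beta_k=0$, and so
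\[
U_0=\sum_k\alpha_k\beta_k\le\|S\|\sum_k|\beta_k| .
\]
Thus $B$ cannot tend to zero.
\end{proof}

We call $P$ a \emph{short point} if some distance vanishes at $P$. We call it a \emph{long point} if it is not short and some distance has a pole there. At a short point, let
\[
A^0=\mathcal A(\delta^0)\ne0,\qquad B^0=\mathcal B(s^0)\ne0
\]
be the leading Laurent coefficients of $A$ and $B$ in a local parameter. Let $E$ be the graph formed by the pairs with $\delta^0_{ij}\ne0$. These are the pairs whose distances vanish to the highest order.

\begin{lemma}[Leading terms at a short point]\label{lem:short}
At a short point the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $A^0B^0=B^0A^0$, and $s^0_{ij}=0$ for every $ij\in E$.
\item Zero is an eigenvalue of $A^0$ of algebraic multiplicity at least two. For a spatial family, $A^0$ is nilpotent.
\item $E$ contains a cycle and is not the complete graph on four vertices.
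\item If the edges of $E$ do not form exactly one triangle, then $B^0$ has a multiple eigenvalue. For a spatial family it then has only one eigenvalue.
\end{enumerate}
\end{lemma}
\begin{proof}
The commutation relation passes to leading coefficients. Lemma~\ref{lem:constant} gives $B\succeq1$, whereas $s_{ij}\to0$ on $E$. This proves (i) and shows that $E$ is not complete.

By \eqref{eq:eigen}, $A$ has the two constant eigenvalues $1\pm\eta$ for a planar family, and it has the characteristic polynomial of $S$ for a spatial family. Since $A$ has a pole at $P$, (ii) follows.

By the Cauchy--Binet formula, the $k$-th elementary symmetric function of the eigenvalues of $\mathcal A(a)$ is a linear combination, with positive coefficients, of the products $\prod_{ij\in F}a_{ij}$ over the forests $F$ with $k$ edges. For $A^0$ it vanishes when $k=2,3$. Hence $E$ is not a forest with two or three edges. It is not a single edge, because $U$ is bounded. This proves (iii).

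If $A^0=u\otimes u$ has rank one, \eqref{eq:dictionary} shows that $E$ is the complete graph on the support of $u$, and so a triangle by (iii). Otherwise $A^0$ has rank two, and by (ii) it is not diagonalizable. It therefore cannot commute with a matrix having three distinct eigenvalues. For a spatial family it is a single nilpotent Jordan block, so $B^0$ is a polynomial in $A^0$. This proves (iv).
\end{proof}

\subsection{Isotropic vectors of a triple}\label{sec:2.3}

Put $\D_3=\{u\in\D:u_4=0\}$. A vector $\zeta$ is \emph{isotropic} if $\langle\zeta,\zeta\rangle=0$.

\begin{lemma}\label{lem:isotropic}
Let $\zeta\in\D_3$ be nonzero and isotropic. Then $\zeta_1,\zeta_2,\zeta_3$ are nonzero and are the vertices of an acute triangle in $\C$. Let $\theta_i$ be the angle at $\zeta_i$, and put $\Delta_i=\zeta_j-\zeta_k$ for each cyclic permutation $(i,j,k)$ of $(1,2,3)$. Up to factors independent of $i$,
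\[
m_i\zeta_i\propto\Delta_i,\qquad |\Delta_i|\propto\sin\theta_i,\qquad m_i\propto\tan\theta_i .
\]
\end{lemma}
\begin{proof}
The vector $\zeta$ is not a complex multiple of a real vector. Since $\sum m_i\zeta_i=0$, it follows that no $\zeta_i$ vanishes and that the three points do not lie on a line. The equations $\sum m_i\zeta_i=\sum(m_i\zeta_i)\zeta_i=0$ give $m_i\zeta_i\propto\Delta_i$, and hence $\sum\Delta_i^2/m_i=0$. The law of sines gives $|\Delta_i|\propto\sin\theta_i$. Up to a factor, the only real linear relation among the unit vectors $\Delta_i^2/|\Delta_i|^2$ has coefficients $\sin2\theta_i$. Therefore $\sin^2\theta_i/m_i\propto\sin2\theta_i$. All three angles are acute, and $m_i\propto\tan\theta_i$.
\end{proof}

\section{The exclusion of quadrilaterals}\label{sec:3}

\begin{proposition}\label{prop:quadrilateral}
At a short point of a planar or spatial family, $E$ contains no cycle of length four. Thus $E$ is a triangle, possibly with one further edge.
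\end{proposition}
\begin{proof}
Suppose that $E$ contains $12,23,34,14$. Only $s^0_{13}$ and $s^0_{24}$ can be nonzero. Put
\[
a=-\tfrac12\sqrt{m_1m_3}\,s^0_{13},\qquad b=-\tfrac12\sqrt{m_2m_4}\,s^0_{24}.
\]

Assume first that $a$ and $b$ are linearly dependent over $\R$. After multiplication by a constant, $s^0$ is real. If $B^0$ were semidefinite, then $s^0$ or $-s^0$ would be the squared distances of four Euclidean points. Those points would coincide, contrary to $B^0\ne0$. So $B^0$ has a positive and a negative eigenvalue. For a spatial family this contradicts Lemma~\ref{lem:short}(iv). For a planar family $\det B^0=0$, so the three eigenvalues are distinct, and the same lemma gives a contradiction.

Hence $a$ and $b$ are independent over $\R$, and $\pm a,\pm b$ are distinct. Let $N$ be the symmetric $4\times4$ matrix whose only nonzero entries are $N_{13}=N_{31}=a$ and $N_{24}=N_{42}=b$. In the coordinates $\sqrt{m_i}\,u_i$, the endomorphism $B^0$ is the compression of $N$ to the hyperplane orthogonal to the unit vector $e=(\sqrt{m_i/M})_i$. Cramer's rule gives $\det(\tau-B^0)=\det(\tau-N)\,e^T(\tau-N)^{-1}e$, that is,
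\begin{equation}\label{eq:compression}
\det(\tau-B^0)=(\tau^2-a^2)(\tau^2-b^2)
\left(\frac{\mu_+}{\tau-a}+\frac{\mu_-}{\tau+a}+\frac{\mu'_+}{\tau-b}+\frac{\mu'_-}{\tau+b}\right),
\end{equation}
where
\[
\mu_\pm=\frac{(\sqrt{m_1}\pm\sqrt{m_3})^2}{2M},\qquad
\mu'_\pm=\frac{(\sqrt{m_2}\pm\sqrt{m_4})^2}{2M}.
\]
At $\tau=0$ the value is $-ab\bigl((\mu_+-\mu_-)b+(\mu'_+-\mu'_-)a\bigr)\ne0$. The family is therefore spatial, and $B^0$ has a single eigenvalue, which is nonzero. Scale $B^0$ so that this eigenvalue is $1$.

Evaluating \eqref{eq:compression} at $\tau=\pm a$ gives
\[
(a-1)^3=2a(a^2-b^2)\mu_+,\qquad (a+1)^3=2a(a^2-b^2)\mu_- .
\]
Thus $a\ne1$, and $\lambda=(a+1)/(a-1)$ satisfies $\lambda^3=\mu_-/\mu_+\in[0,1)$. Let
\[
F(\lambda)=(1+\lambda)(1-\lambda)^2=1-\lambda-\lambda^2+\lambda^3 .
\]
Then $F(\lambda)=8a/(a-1)^3$, so $\mu_+F(\lambda)=4/(a^2-b^2)$. In the same way, $\lambda'=(b+1)/(b-1)$ has its cube in $[0,1)$, and $\mu'_+F(\lambda')=4/(b^2-a^2)$. Consequently
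\[
\mu_+F(\lambda)+\mu'_+F(\lambda')=0 .
\]
If $\lambda$ is real, then $F(\lambda)>0$. Otherwise $\lambda=\rho e^{\pm2\pi\mathrm i/3}$ with $\rho>0$, and $\operatorname{Re}F(\lambda)=1+\rho/2+\rho^2/2+\rho^3>0$. The same holds for $\lambda'$, a contradiction. The last assertion now follows from Lemma~\ref{lem:short}(iii).
\end{proof}

\section{The exclusion of spatial families}\label{sec:4}

\begin{theorem}\label{thm:spatial}
For any four positive masses there is no spatial family.
\end{theorem}

Suppose there is one. A nonconstant distance has a zero, so there is a short point $P$. By Proposition~\ref{prop:quadrilateral} we may assume that $E$ contains the triangle $123$. Let $\nu\in\D$ be the real unit vector orthogonal to $\D_3$ given by
\[
\nu_1=\nu_2=\nu_3=\beta=\sqrt{\frac{m_4}{MM_3}},\qquad \nu_4=-\frac{M_3\beta}{m_4}=-\frac1{M\beta}.
\]

\subsection{Coordinates adapted to the leading term}\label{sec:4.1}

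\begin{lemma}\label{lem:triangle}
The graph $E$ is the triangle $123$, and $A^0$ is a multiple of $\zeta\otimes\zeta$ for an isotropic vector $\zeta\in\D_3$. At least two of $s_{14},s_{24},s_{34}$ have the order of $B$.
\end{lemma}
\begin{proof}
Suppose that $14\in E$. Since $s^0$ vanishes on the triangle, \eqref{eq:dictionary} gives $B^0=\nu\otimes v+v\otimes\nu$, where $v\in\D$ is defined by $2\nu_{i4}v_{i4}=s^0_{i4}$. This matrix is singular and has only one eigenvalue, so it is nilpotent. The equations $\tr B^0=\tr(B^0)^2=0$ give $\langle\nu,v\rangle=\langle v,v\rangle=0$. Thus $v$ is a nonzero isotropic vector of $\D_3$. But $s^0_{14}=0$ gives $v_1=0$, contrary to Lemma~\ref{lem:isotropic}. The edges $24$ and $34$ are excluded in the same way.

Now $A^0$ annihilates $\nu$ and is nilpotent on the plane $\D_3$, which gives its form. Commutation implies $B^0\zeta\in\C\zeta$. Hence $\langle\nu,B^0\zeta\rangle=0$, or $\sum_{i\le3}m_i\zeta_is^0_{i4}=0$. Since $s^0\ne0$ and no $\zeta_i$ vanishes, at least two of the $s^0_{i4}$ are nonzero.
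\end{proof}

Normalize $\langle\zeta,\bar\zeta\rangle=1$. The basis $(\zeta,\nu,\bar\zeta)$ has dual basis $(\bar\zeta,\nu,\zeta)$. In this basis the symmetric endomorphisms $A$ and $B$ have matrices
\[
A=\begin{pmatrix}h&p&T\\ \ell&g&p\\ f&\ell&h\end{pmatrix},\qquad
B=\begin{pmatrix}\tilde h&\tilde p&\tilde T\\ \tilde\ell&\tilde g&\tilde p\\ \tilde f&\tilde\ell&\tilde h\end{pmatrix}.
\]
Here $T\approx\delta_{12}$, and the other entries of $A$ are $o(T)$. Choose a holomorphic germ $\epsilon$ with $\epsilon^3=1/T$, so that $r_{12}\approx r_{13}\approx r_{23}\approx\epsilon$. By \eqref{eq:AB}, the entries $\tilde h,\tilde T,\tilde f$ involve only $s_{12},s_{13},s_{23}$, and therefore
\[
\tilde h,\ \tilde T,\ \tilde f=O(\epsilon^2).
\]
The $11$, $12$ and $21$ entries of $AB=BA$ are
\begin{align}
T\tilde f&=\tilde p\ell-p\tilde\ell+\tilde Tf,\label{eq:c1}\\
T\tilde\ell&=(g-h)\tilde p-(\tilde g-\tilde h)p+\tilde T\ell,\label{eq:c2}\\
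(\tilde g-\tilde h)\ell&=(g-h)\tilde\ell+p\tilde f-\tilde pf.\label{eq:c3}
\end{align}
The characteristic polynomial $\chi(\tau)=\tau^3-e_1\tau^2+e_2\tau-e_3$ of $A$ has constant coefficients. Expanding the determinant gives
\begin{equation}\label{eq:spectrum}
\begin{gathered}
2h=e_1-g,\qquad Tf=h^2+2gh-2p\ell-e_2,\\
T\ell^2=-\chi(g)-2p\ell(g-h)-fp^2 .
\end{gathered}
\end{equation}
Finally, \eqref{eq:dictionary} gives, for distinct $i,j\le3$,
\begin{align}
M\delta_{i4}&=g+(p\zeta_i+\ell\bar\zeta_i)/\beta,\label{eq:outer}\\
\delta_{ij}&=-T\zeta_i\zeta_j-\beta p(\zeta_i+\zeta_j)-\beta^2g-h(\zeta_i\bar\zeta_j+\bar\zeta_i\zeta_j)
-\beta\ell(\bar\zeta_i+\bar\zeta_j)-f\bar\zeta_i\bar\zeta_j.\label{eq:inner}
\end{align}

\subsection{Estimates for the matrix entries}\label{sec:4.2}

\begin{lemma}\label{lem:entries}
The distances $r_{14},r_{24},r_{34}$ are finite and nonzero at $P$, the entry $p$ is bounded, and $\tilde g(P)\ne0$. Moreover $\ell,\tilde\ell=O(\epsilon^3)$. Each of $g$, $h$ and $Tf$ is a constant plus $O(\epsilon^3)$, and $\sigma=g(P)$ is positive.
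\end{lemma}
\begin{proof}
Let $b\succeq1$ be a largest entry of $B$. By Lemma~\ref{lem:triangle}, two of the $\delta_{i4}$ are bounded. Suppose that the third, say $D=\delta_{14}$, is unbounded. Then $D\prec T$. Formula \eqref{eq:AB} gives $\ell=\langle\zeta,A\nu\rangle\approx D$, because $\zeta_1\ne0$, and it gives $p,g=O(D)$. From \eqref{eq:spectrum} we obtain successively $h=O(D)$, $f=O(D^2/T)$ and $T\ell^2=O(D^3)$. This contradicts $D\prec T$.

So $g,p,\ell$ are bounded. By \eqref{eq:spectrum}, $h$ is bounded, $f=O(1/T)$ and $\ell\to0$. Equations \eqref{eq:c2}, \eqref{eq:c1} and \eqref{eq:c3} then give, in this order,
\begin{equation}\label{eq:rough}
\tilde\ell=O(b/T),\qquad \tilde f=O(b/T),\qquad (\tilde g-\tilde h)\ell=O(b/T).
\end{equation}
Substituting \eqref{eq:c1} in $\tr AB$, we also have
\[
U_0=g\tilde g+3\tilde p\ell+p\tilde\ell+O(\epsilon^2).
\]

Suppose that $\tilde g\prec b$. Then only $\tilde p$ has order $b$, so $B^0$ is a multiple of $\zeta\otimes\nu+\nu\otimes\zeta$. By \eqref{eq:dictionary}, all three $s_{i4}$ have order $b$. Hence $g,p,\ell=O(|b|^{-3/2})$, and $g\tilde g\to0$, $p\tilde\ell\to0$. Also $\tilde p\ell\to0$: this follows from $\ell\to0$ if $b$ is bounded, and from $b\ell=O(|b|^{-1/2})$ otherwise. We obtain $U_0=0$, which is false. Therefore $\tilde g\approx b$, and \eqref{eq:rough} gives $\ell=O(1/T)$.

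Along a spatial family $B$ is invertible, so $\Pi(A)=0$, where the minimal polynomial $\Pi$ of $S$ has simple positive roots. Conjugation by $\diag(T^{1/2},1,T^{-1/2})$ transforms $A$ into
\[
\begin{pmatrix}h&pT^{-1/2}&1\\ \ell T^{1/2}&g&pT^{-1/2}\\ fT&\ell T^{1/2}&h\end{pmatrix}.
\]
This matrix is bounded, and the off-diagonal entries of its middle row and column are $O(T^{-1/2})$. The central entry of $\Pi(A)=0$ thus gives $\Pi(g)=O(1/T)$. Hence $g=\sigma+O(\epsilon^3)$ for a root $\sigma$ of $\Pi$. The assertions about $h$ and $Tf$ follow from \eqref{eq:spectrum}.

Since $\sigma\ne0$ and the $\zeta_i$ are distinct, \eqref{eq:outer} shows that at most one $\delta_{i4}$ vanishes at $P$. If $b$ were unbounded, two would vanish by Lemma~\ref{lem:triangle}. So $b\approx1$, and the remaining assertions follow.
\end{proof}

\subsection{The heptagon and the pentagon}\label{sec:4.3}

For $\{i,j,k\}=\{1,2,3\}$, define the nonzero numbers
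\[
\gamma_k=\lim\frac{\epsilon\,m_im_j}{r_{ij}} .
\]
Equation \eqref{eq:inner} and the boundedness of $U$ give
\begin{equation}\label{eq:gamma}
\gamma_k^3=-m_i^3m_j^3\zeta_i\zeta_j\propto\frac1{m_k^3\zeta_k},\qquad \gamma_1+\gamma_2+\gamma_3=0 .
\end{equation}
Put
\[
\Lambda=\sum_k\gamma_k\left(\frac1{\zeta_i}+\frac1{\zeta_j}\right)=-\sum_k\frac{\gamma_k}{\zeta_k}.
\]

\begin{lemma}\label{lem:polygons}
We have $\Lambda\ne0$, and $\zeta_1,\zeta_2,\zeta_3$ are not three vertices of a regular pentagon.
\end{lemma}
\begin{proof}
We use the notation of Lemma~\ref{lem:isotropic}. Suppose that $\Lambda=0$. Then $(\gamma_k/\zeta_k)$ and $(m_k\zeta_k)$ both solve $\sum u_k=\sum u_k\zeta_k=0$, so $\gamma_k\propto m_k\zeta_k^2$. Cubing and comparing with \eqref{eq:gamma} shows that $m_k^6\zeta_k^7$ is independent of $k$. Equivalently,
\[
\Delta_k^7\propto m_k .
\]
The exterior angles $\pi-\theta_k$ are therefore multiples of $2\pi/7$. As the triangle is acute, its angles are $\pi/7,3\pi/7,3\pi/7$. Taking moduli shows that $\sin^6\theta_k\cos\theta_k$ is independent of $k$. However,
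\[
\sin^6\frac\pi7\cos\frac\pi7<\frac1{64}<\frac{27}{64}\cdot\frac17<\sin^6\frac{3\pi}7\cos\frac{3\pi}7 .
\]
Thus $\Lambda\ne0$.

An acute triangle with vertices among those of a regular pentagon has angles $\pi/5$, $2\pi/5$, $2\pi/5$. Label it so that $\theta_1=\pi/5$. By \eqref{eq:gamma} and Lemma~\ref{lem:isotropic}, $|\gamma_k|^3\propto\cos^2\theta_k/\sin^3\theta_k$. Hence $|\gamma_2|=|\gamma_3|$ and
\[
\left|\frac{\gamma_1}{\gamma_2}\right|^3=\left(\frac{1+\sqrt5}2\right)^7>8 .
\]
Then $|\gamma_1|>|\gamma_2|+|\gamma_3|$, contrary to \eqref{eq:gamma}.
\end{proof}

\subsection{Expansion of the commutation relation}\label{sec:4.4}

\begin{proof}[Proof of Theorem~\ref{thm:spatial}]
Put $t=p/(\beta\sigma)$ and $t_0=t(P)$. By \eqref{eq:outer} and Lemma~\ref{lem:entries}, we have $1+t_0\zeta_i\ne0$ and
\begin{equation}\label{eq:souter}
s_{i4}=\psi_i(t)+O(\epsilon^3),\qquad \psi_i(t)=\left(\frac\sigma M(1+t\zeta_i)\right)^{-2/3},
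\end{equation}
for suitable holomorphic branches near $t_0$. By \eqref{eq:inner}, there are constants $c_{ij}$ such that
\[
\delta_{ij}=-T\zeta_i\zeta_j\left[1+\epsilon^3\left(\beta p\Bigl(\frac1{\zeta_i}+\frac1{\zeta_j}\Bigr)+c_{ij}\right)+O(\epsilon^6)\right].
\]
It follows that, for $\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{eq:sinner}
-m_im_j\zeta_i\zeta_js_{ij}=\epsilon^2\gamma_k\left[1-\frac23\epsilon^3\left(\beta p\Bigl(\frac1{\zeta_i}+\frac1{\zeta_j}\Bigr)+c_{ij}\right)+O(\epsilon^6)\right].
\end{equation}

We first expand $\tilde\ell=\langle\nu,B\zeta\rangle$. By \eqref{eq:AB},
\[
\frac{2\tilde\ell}\beta=M_3\sum_{i\le3}m_i\zeta_is_{i4}-\sum_{i<j\le3}m_im_j(\zeta_i+\zeta_j)s_{ij}.
\]
Since $\tilde\ell=O(\epsilon^3)$, equations \eqref{eq:souter} and \eqref{eq:sinner} yield
\begin{equation}\label{eq:first}
M_3\,\varphi(t)=-\Lambda\epsilon^2+O(\epsilon^3),\qquad \varphi(t):=\sum_{i\le3}m_i\zeta_i\psi_i(t).
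\end{equation}

Next, $\tilde f=\langle\zeta,B\zeta\rangle$ is the sum of the three expressions \eqref{eq:sinner}. Because $\sum\gamma_k=0$, there is a constant $c$ with
\[
T\tilde f=-\tfrac23\epsilon^2(\beta^2\sigma\Lambda t+c)+O(\epsilon^5).
\]
On the other hand, \eqref{eq:c1} gives $T\tilde f=\epsilon^3v+O(\epsilon^5)$, where
\[
v=\tilde p\,(T\ell)-p\,(T\tilde\ell)
\]
is bounded. Thus $\beta^2\sigma\Lambda t_0+c=0$, and
\begin{equation}\label{eq:second}
-\tfrac23\beta^2\sigma\Lambda\,(t-t_0)=\epsilon v+O(\epsilon^3).
\end{equation}
By \eqref{eq:AB} and \eqref{eq:souter}, $\tilde p$ and $\tilde g$ are holomorphic functions of $t$ up to $O(\epsilon^2)$. Equations \eqref{eq:c2} and \eqref{eq:c3} give
\[
T\tilde\ell=(g-h)\tilde p-\tilde gp+O(\epsilon^2),\qquad
\tilde g\,(T\ell)=(g-h)T\tilde\ell-\tilde p\,(Tf)+O(\epsilon^2).
\]
By Lemma~\ref{lem:entries}, we conclude that $v=V(t)+O(\epsilon^2)$ for a function $V$ holomorphic near $t_0$.

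If $v(P)=0$, then $V(t)=O(t-t_0)$, and \eqref{eq:second} gives $t-t_0=O(\epsilon^3)$. This contradicts \eqref{eq:first}, since $\Lambda\ne0$. Hence
\begin{equation}\label{eq:vnonzero}
v(P)\ne0,
\end{equation}
and $t-t_0\approx\epsilon$. Now \eqref{eq:first} forces $\varphi(t_0)=\varphi'(t_0)=0$.

The nonzero weights $m_i\zeta_i$ annihilate the affine functions of $\zeta_i$. So there is $\mu\ne0$ such that $\sum m_i\zeta_iH(\zeta_i)$ is $\mu$ times the second divided difference of $H$ at $\zeta_1,\zeta_2,\zeta_3$, for every function $H$. From $\varphi(t_0)=0$ we obtain $\psi_i(t_0)=a_0+a_1\zeta_i$ for some constants $a_0,a_1$. Then
\[
\varphi'(t_0)=-\frac23\sum_{i\le3}m_i\zeta_i\,\frac{\zeta_i(a_0+a_1\zeta_i)}{1+t_0\zeta_i}
=-\frac23\,\frac{\mu\,(a_1-a_0t_0)}{\prod_{i\le3}(1+t_0\zeta_i)} .
\]
Thus $a_1=a_0t_0$, and $\psi_i(t_0)=a_0(1+t_0\zeta_i)$.

If $t_0=0$, then $p(P)=0$ and the three values $s_{i4}(P)$ are equal. Since $\sum m_i\bar\zeta_i=0$, this gives $\tilde p(P)=0$. Hence $v(P)=0$, contrary to \eqref{eq:vnonzero}. If $t_0\ne0$, cubing $\psi_i(t_0)=a_0(1+t_0\zeta_i)$ shows that $(1+t_0\zeta_i)^5$ is independent of $i$. The points $\zeta_i$ are then three vertices of a regular pentagon, contrary to Lemma~\ref{lem:polygons}.
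\end{proof}

\section{Short points of a planar family}\label{sec:5}

In Sections~\ref{sec:5}--\ref{sec:7} the family is planar. Put $z=x^1+\mathrm ix^2$ and $w=x^1-\mathrm ix^2$, so that $s_{ij}=z_{ij}w_{ij}$. As in \cite{AK}, set
\[
Z_{ij}=\delta_{ij}z_{ij}=\frac1{r_{ij}w_{ij}},\qquad W_{ij}=\delta_{ij}w_{ij}=\frac1{r_{ij}z_{ij}} .
\]
Equation \eqref{eq:eigen} becomes
\begin{equation}\label{eq:zw}
\sum_{j\ne i}m_jZ_{ij}=z_i+\eta w_i,\qquad \sum_{j\ne i}m_jW_{ij}=w_i+\eta z_i .
\end{equation}
We call these the $Z$ equation and the $W$ equation of body $i$. The system is symmetric in $z$ and $w$. From $U=\langle w,Az\rangle=\langle z,Aw\rangle$ and $\eta\ne0$ we obtain
\begin{equation}\label{eq:virial}
U_0=\langle z,w\rangle+\eta\langle w,w\rangle,\qquad \langle z,z\rangle=\langle w,w\rangle .
\end{equation}

Write $\kappa_i=m_i^{-1/2}$. A triple of bodies is \emph{resonant} if one of its three numbers $\kappa_i$ is the sum of the other two. This mass relation appears for central configurations in \cite[Section~5.3]{AK}.

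\begin{proposition}\label{prop:short}
At a short point $P$ of a planar family, the three distances of a resonant triple vanish to the same order, and the other three distances are finite and nonzero. If the triple is $123$ and $\kappa_3=\kappa_1+\kappa_2$, then
\begin{equation}\label{eq:stewart}
s_{23}:s_{13}:s_{12}\longrightarrow\kappa_1^2:\kappa_2^2:\kappa_3^2,\qquad
\kappa_3s_{34}(P)=\kappa_1s_{14}(P)+\kappa_2s_{24}(P).
\end{equation}
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:quadrilateral} we may assume $r_{12}\approx r_{13}\approx r_{23}\approx\epsilon\to0$. The three differences $z_{ij}$ of the triple have a common order $L_z$. Indeed, $z_{12}\prec z_{13}$ would give $z_{23}\approx z_{13}$, and then $w_{12}\succ w_{13},w_{23}$, which is impossible. The three differences $w_{ij}$ have the common order $L_w=\epsilon^2/L_z$. By symmetry we may assume $L_w\preceq L_z$, so $L_w\to0$.

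Let $z^*,w^*$ be the orthogonal projections of $z,w$ to $\D_3$. They have orders $L_z,L_w$. With $c=m_4M/M_3$, we have
\[
z_{4i}=\frac M{M_3}z_4-z_i^*,\qquad w_{4i}=\frac M{M_3}w_4-w_i^*,\qquad
\langle z,w\rangle=\langle z^*,w^*\rangle+cz_4w_4,
\]
and similar formulas for $\langle z,z\rangle$ and $\langle w,w\rangle$. Thus \eqref{eq:virial} gives
\begin{equation}\label{eq:virial4}
U_0=cw_4(z_4+\eta w_4)+O(\epsilon^2),\qquad \langle z^*,z^*\rangle=c(w_4^2-z_4^2)+O(\epsilon^2).
\end{equation}

\emph{Step 1: $w_4\succ L_w$.}
Otherwise \eqref{eq:virial4} gives $z_4\approx1/w_4\succeq1/L_w\succ L_z$, so $z_{4i}\approx z_4$ for $i\le3$. The $W$ equation of body 4 shows that the largest $\delta_{i4}$ has order at least $z_4/L_w$, which is unbounded. In the $Z$ equation of body 4 the leading terms on the left must then cancel, so two of the $\delta_{i4}$ are unbounded. For these two indices, $w_{4i}=s_{i4}/z_{4i}\prec L_w$. This contradicts $w_{ij}\approx L_w$.

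Hence $w_{4i}=\frac M{M_3}w_4\bigl(1+O(L_w/w_4)\bigr)$. Multiplying the $Z$ equation of body 4 by $cw_4$ and using \eqref{eq:virial4}, we get
\begin{equation}\label{eq:outerU}
U_0=\sum_{i\le3}\frac{m_im_4}{r_{i4}}\bigl(1+O(L_w/w_4)\bigr)+O(\epsilon^2).
\end{equation}

\emph{Step 2: no $r_{i4}$ vanishes, and $1,z_4,L_z\preceq w_4$.}
If one $r_{i4}$ vanishes, then two do, by \eqref{eq:outerU}. For these two indices $z_{4i}\prec1/w_4$. Then $L_z\prec1/w_4$, and the third distance $r_{i4}$ vanishes as well. This contradicts Lemma~\ref{lem:constant}. So the $\delta_{i4}$ are bounded. By \eqref{eq:outerU}, some $r_{i4}$ is finite; relabel the triple so that $r_{34}\approx1$.

The $W$ equation of body 4 gives $z_4\preceq w_4$, and then \eqref{eq:virial4} gives $w_4\succeq1$. Since $z_{43}\approx1/w_4$, we have $z_3^*=O(w_4)$. Also $\langle z^*,z^*\rangle=O(w_4^2)$. If $L_z\succ w_4$, the leading coefficient of $z^*$ would be an isotropic vector of $\D_3$ with vanishing third entry, contrary to Lemma~\ref{lem:isotropic}.

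\emph{Step 3: $w_4$ is bounded.}
Suppose that $T=w_4\to\infty$. By \eqref{eq:virial4}, $z_4=-\eta T+O(1/T)$. Hence $z_3^*\approx T$, and
\[
L_z\approx T,\qquad L_w\approx\epsilon^2/T,\qquad z_{4i}\sim z_{3i},\qquad r_{i4}\approx T\qquad(i=1,2).
\]
The $W$ equation of body 4 now reads
\[
\frac{m_3M}{M_3}\,\delta_{34}=1-\eta^2+O(T^{-2}),
\]
so $1/r_{34}$ is a constant plus $O(T^{-2})$. In the difference of the $W$ equations of bodies 1 and 2, the right side has order $T$, while $W_{14},W_{24}=O(T^{-2})$. The terms internal to the triple have order $1/(\epsilon T)$, and so $\epsilon\preceq T^{-2}$. Consequently \eqref{eq:outerU} gives $m_1/r_{14}+m_2/r_{24}=O(T^{-2})$. Each summand has order $1/T$, and therefore
\begin{equation}\label{eq:ratio}
\frac{z_{13}}{z_{23}}\sim\frac{s_{14}}{s_{24}}\longrightarrow\frac{m_1^2}{m_2^2}.
\end{equation}

In the $Z$ equations of the triple, the internal terms have order $T/\epsilon^3$ and all other terms are $O(T)$. Thus
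\begin{equation}\label{eq:circulation}
m_1m_2Z_{12}\sim m_2m_3Z_{23}\sim m_3m_1Z_{31}.
\end{equation}
Put $U_{ij}=m_im_j/r_{ij}$, so that $U_{ij}^3=m_i^3m_j^3Z_{ij}/z_{ij}$. Equations \eqref{eq:ratio} and \eqref{eq:circulation} give
\[
\left(\frac{U_{13}}{U_{23}}\right)^3\sim\frac{m_1^2}{m_2^2}\,\frac{z_{23}}{z_{31}}\longrightarrow-1,\qquad
\left(\frac{U_{12}}{U_{23}}\right)^3\sim\frac{m_1^2}{m_3^2}\,\frac{z_{23}}{z_{12}},
\]
and the second expression has a nonzero real limit. So $U_{13}/U_{23}\to-\omega$ for a cube root of unity $\omega$. As $U_{12}+U_{13}+U_{23}$ is bounded, $U_{12}/U_{23}\to\omega-1$. But $(\omega-1)^3$ is either zero or $\pm3\sqrt3\,\mathrm i$, a contradiction.

\emph{Step 4: the limiting triple.}
All positions are now bounded, and the $r_{i4}$ are finite and nonzero. The internal terms $Z_{ij}\approx1/(\epsilon L_w)$ and $W_{ij}\approx1/(\epsilon L_z)$ are unbounded. Hence \eqref{eq:circulation} holds, together with its analogue for $W$. Since $Z_{ij}/W_{ij}=z_{ij}/w_{ij}$, the leading coefficients of $(z_{23},z_{31},z_{12})$ and $(w_{23},w_{31},w_{12})$ are proportional. Since $z_{ij}^4=Z_{ij}/W_{ij}^3$, they are proportional to
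\[
(\xi_1\kappa_1,\xi_2\kappa_2,\xi_3\kappa_3),\qquad \xi_k^4=1 .
\]
These three numbers sum to zero. Each is real or purely imaginary, so all three are of the same kind, and the triple is resonant. If $\kappa_3=\kappa_1+\kappa_2$, the ratios are $\kappa_1:\kappa_2:-\kappa_3$. This gives the first part of \eqref{eq:stewart}. It also gives $\kappa_3z_3=\kappa_1z_1+\kappa_2z_2$ at $P$. As $w_1=w_2=w_3$ at $P$, the second part follows.
\end{proof}

\section{Long points of a planar family}\label{sec:6}

\begin{proposition}\label{prop:long}
At a long point of a planar family, the bodies can be ordered as $(a,c,d,b)$ so that
\begin{equation}\label{eq:links}
r_{ac}^3\to m_a+m_c,\qquad r_{cd}^3\to m_c+m_d,\qquad r_{db}^3\to m_d+m_b,
\end{equation}
while the other three distances have poles, with
\begin{equation}\label{eq:poles}
s_{ad}:s_{cb}:s_{ab}\longrightarrow m_d:m_c:(m_c+m_d).
\end{equation}
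Moreover, for some choice of signs,
\begin{equation}\label{eq:chain}
m_a\sqrt{m_d}\pm m_b\sqrt{m_c}\pm\frac{m_am_b}{\sqrt{m_c+m_d}}=0 .
\end{equation}
\end{proposition}

We call $(a,c,d,b)$ the \emph{chain} of the long point. It is defined up to reversal.

\begin{proof}
At a long point the $\delta_{ij}$ are bounded and the positions are not. Let $T$ be a largest entry of $(z,w)$, and let $(\hat z,\hat w)\ne0$ be the limit of $(z,w)/T$. If $\hat z_i\ne\hat z_j$, then $W_{ij}=O(1/T)$. If $\hat w_i\ne\hat w_j$, then $Z_{ij}=O(1/T)$. Let $R$ be a level set of $\hat z$ and $C$ a level set of $\hat w$. Summing \eqref{eq:zw} over these sets with weights $m_i$ cancels the internal terms and gives
\begin{equation}\label{eq:levels}
\sum_{i\in R}m_i(\hat w_i+\eta\hat z_i)=0,\qquad \sum_{i\in C}m_i(\hat z_i+\eta\hat w_i)=0 .
\end{equation}

\emph{Step 1: the graph of levels.}
Form a bipartite graph $G$ whose vertices are the level sets of $\hat z$ and of $\hat w$. Each vertex carries the corresponding value. Each distinct limit point $(\hat z_i,\hat w_i)$ is an edge of $G$. By \eqref{eq:levels}, the value at a leaf is $-1/\eta$ times the value at its neighbor. So two leaves never share a neighbor. Since $\eta\ne1$, a component with a single edge has both values zero, so it is the limit point $(0,0)$.

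As $G$ has at most four edges and $(\hat z,\hat w)\ne0$, only four possibilities remain. The graph is a path of three edges, such a path together with an isolated edge, a cycle of four edges, or a path of four edges.

In the first case two bodies $i,i'$ have the same limit point. An adjacent edge of $G$ carries a single body $j$. By symmetry assume that $\{i,i',j\}$ is a level set of $\hat w$, so $\hat z_j\ne\hat z_i$. Then \eqref{eq:levels} implies $\hat z_i+\eta\hat w_i\ne0$. Since $Z_{ii'}=o(T)$, the $Z$ equation of body $i$ gives $Z_{ij}\approx T$. Hence $r_{ij}\approx1$ and $w_{ij}\approx1/T$. The same holds for $i'$. Therefore $w_{ii'}=O(1/T)$ and $z_{ii'}=o(T)$, so $r_{ii'}\to0$. This is impossible at a long point.

\emph{Step 2: cancellation of the long-range terms.}
The four limit points are thus distinct, and each level set has at most two bodies. Call a pair $ij$ a \emph{link} if it is a level set. For a link with $\hat w_i=\hat w_j$, the difference of the two $Z$ equations is
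\[
(m_i+m_j)\delta_{ij}z_{ij}=z_{ij}+\eta w_{ij}+O(1/T).
\]
This first gives $(m_i+m_j)\delta_{ij}\to1$, then $w_{ij}\approx1/T$, and finally
\[
(m_i+m_j)\delta_{ij}=1+O(T^{-2}).
\]
The same holds for a link with $\hat z_i=\hat z_j$. Thus each link contributes a constant plus $O(T^{-2})$ to $U$. For the other pairs, $s_{ij}\sim T^2\hat z_{ij}\hat w_{ij}$. Since $U$ is constant,
\begin{equation}\label{eq:cancel}
\sum_{ij\text{ not a link}}\frac{m_im_j}{\sqrt{\hat z_{ij}\hat w_{ij}}}=0
\end{equation}
for some choice of the square roots.

\emph{Step 3: the three remaining graphs.}
If $G$ is a cycle, there are two terms in \eqref{eq:cancel}, and their radicands are opposite. Their ratio is purely imaginary, so they cannot cancel.

If $G$ is a path of three edges with an isolated edge, label the bodies so that $\hat w_1=\hat w_2$, $\hat z_2=\hat z_3$ and $\hat z_4=\hat w_4=0$. The center of mass is at the origin, so
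\[
\hat z\propto(m_2+m_3,-m_1,-m_1,0),\qquad \hat w\propto(-m_3,-m_3,m_1+m_2,0).
\]
Up to a common factor, the radicands for $13,14,34$ are negative and the radicand for $24$ is positive. The one real term cannot cancel against the three imaginary ones.

So $G$ is a path of four edges. After exchanging $z$ and $w$ if necessary, the level sets of $\hat z$ are $\{a,c\},\{d,b\}$, and those of $\hat w$ are $\{a\},\{c,d\},\{b\}$. Step~2 gives \eqref{eq:links}. The second equation of \eqref{eq:levels}, applied to the three level sets of $\hat w$, gives
\[
(m_c+m_d)\hat w_c=m_c\hat w_a+m_d\hat w_b .
\]
Since $\hat z_{ad}=\hat z_{cb}=\hat z_{ab}$, this proves \eqref{eq:poles}. Then \eqref{eq:cancel} becomes \eqref{eq:chain}.
\end{proof}

\section{The exclusion of planar families}\label{sec:7}

\begin{theorem}\label{thm:planar}
For any four positive masses and any $\eta\in(0,1)$ there is no planar family.
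\end{theorem}
\begin{proof}
Suppose there is one. Say that a triple \emph{collapses} if its distances vanish at some point of $X$. Such a triple is resonant, by Proposition~\ref{prop:short}. The same proposition shows that no distance has a pole at a short point. Since some distance is nonconstant, there is a long point. The three distances with a pole there must each vanish somewhere, and together they involve all four bodies. So at least two triples collapse.

\emph{Step 1: exactly two triples collapse.}
Suppose that three triples are resonant, and order the bodies so that $\kappa_1\le\kappa_2\le\kappa_3\le\kappa_4$. If $123$ and $124$ are both resonant, then $\kappa_3=\kappa_4$ and neither $134$ nor $234$ is resonant. So $134$ and $234$ are resonant, together with one of $123$ and $124$. It follows that
\[
(\kappa_1,\kappa_2,\kappa_3,\kappa_4)\propto(1,1,2,3)\quad\text{or}\quad(1,1,1,2).
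\]
Relation \eqref{eq:chain} is homogeneous in the masses, so we may test it at these integer values. It would make $\sqrt{\kappa_c^2+\kappa_d^2}$ rational. But $\kappa_c^2+\kappa_d^2\in\{2,5,10,13\}$.

Thus exactly two triples collapse. We drop the ordering and label them $123$ and $124$.

\emph{Step 2: two constant ratios.}
The distance $r_{34}$ has no zero, so it is constant. Hence bodies 3 and 4 are consecutive in every chain. Consider
\[
F_1=\frac{r_{13}r_{14}}{r_{12}},\qquad F_2=\frac{r_{23}r_{24}}{r_{12}} .
\]
Both are finite and nonzero at every short point. They are also finite and nonzero at a long point with chain $(1,3,4,2)$ or $(1,4,3,2)$. In any other admissible chain, $34$ is an end link and $12$ is the other end link; there $F_1F_2$ has a pole. So $F_1F_2$ has no zero. It is therefore constant, and these other chains do not occur.

It follows that $F_1$ and $F_2$ have no zeros or poles. They are constants, and they are positive because they are positive on the real arc. For the same reason $r_{34}>0$. The distances $r_{13}$ and $r_{14}$ have zeros and hence poles, so both chains $(1,3,4,2)$ and $(1,4,3,2)$ occur. Evaluating $|F_1|^2$ at each of them by \eqref{eq:links} and \eqref{eq:poles} gives
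\[
F_1^2=\frac{m_4(m_1+m_3)^{2/3}}{m_3+m_4}=\frac{m_3(m_1+m_4)^{2/3}}{m_3+m_4}.
\]
The function $(m_1+m)^{2/3}/m$ is strictly decreasing for $m>0$. Hence $m_3=m_4$. Using the same evaluation for $F_2$ and $r_{34}$, we obtain
\begin{equation}\label{eq:constants}
F_i^2=\tfrac12(m_i+m_3)^{2/3}\quad(i=1,2),\qquad s_{34}=(2m_3)^{2/3}.
\end{equation}

\emph{Step 3: the contradiction.}
With $m_3=m_4$, relation \eqref{eq:chain} reads $|\kappa_1^2\pm\kappa_2^2|=\kappa_3^2/\sqrt2$. If $\kappa_3=|\kappa_1-\kappa_2|$, the left side is at least $\kappa_3(\kappa_1+\kappa_2)>\kappa_3^2$. So the resonance of $123$ is
\[
\kappa_3=\kappa_1+\kappa_2 .
\]
In particular $m_1,m_2>m_3$, and \eqref{eq:constants} gives $F_1^2,F_2^2>s_{34}/2$. Let $P$ be a point at which $123$ collapses. The first part of \eqref{eq:stewart} gives $s_{14}(P)=F_1^2\kappa_3^2/\kappa_2^2$ and $s_{24}(P)=F_2^2\kappa_3^2/\kappa_1^2$. The second part and the arithmetic--geometric mean inequality then give
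\[
s_{34}=\kappa_3\left(\frac{\kappa_1}{\kappa_2^2}F_1^2+\frac{\kappa_2}{\kappa_1^2}F_2^2\right)
>\frac{\kappa_1+\kappa_2}{\sqrt{\kappa_1\kappa_2}}\,s_{34}\ge2s_{34}.
\]
This is impossible, since $s_{34}>0$.
\end{proof}

\section{Completion of the four-body argument}\label{sec:8}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:reduction}, it suffices to show that only finitely many distance vectors occur. The same lemma shows that each $S$-balanced configuration is congruent to an $S'$-balanced configuration of affine dimension $k$ in $\R^k$. Here $k\le3$, and $S'$ is a diagonal matrix whose entries are positive eigenvalues of $S$. There are finitely many such matrices $S'$; fix one.

If $k=1$, or if $k=2$ and $S'$ is scalar, the configurations are central with a fixed multiplier. There are finitely many similarity classes, by \cite{Moulton} and \cite[Theorem~1]{HM}, and the multiplier fixes the size in each class.

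In the remaining cases, either $k=3$, or $k=2$ and a fixed dilation and an ordering of the axes reduce $S'$ to $\diag(1+\eta,1-\eta)$ with $0<\eta<1$. The configurations form a semialgebraic set. Such a set is a finite union of Nash submanifolds, each Nash diffeomorphic to an open cube \cite[Proposition~2.9.10]{BCR}. If infinitely many distance vectors occurred, some distance would be nonconstant on one of these cubes, and hence on an open segment in it. This segment would be a spatial or planar family, contrary to Theorem~\ref{thm:spatial} or Theorem~\ref{thm:planar}.

The statement on relative equilibria is the case $S=-\Omega^2$.
\end{proof}

\begin{corollary}\label{cor:bound}
If $S$ has $N$ distinct positive eigenvalues, then for any four positive masses the number of $O(S)$-orbits of $S$-balanced configurations is at most $4\cdot7^{14}\binom{N+2}3$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:reduction}, every distance vector is realized by an $S'$-balanced configuration in $\R^3$, where the diagonal of $S'$ is one of the $\binom{N+2}3$ multisets of three positive eigenvalues of $S$. Fix $S'$. Use nine centered coordinates and six variables $y_{ij}$ subject to $y_{ij}^2|q_i-q_j|^2=1$, and write $y_{ij}^3$ for $r_{ij}^{-3}$ in \eqref{eq:balanced}. This defines a real algebraic subset of $\R^{15}$ by equations of degree at most four.

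Milnor's theorem \cite[Theorem~2]{Milnor} bounds the sum of the Betti numbers of a subset of $\R^m$ defined by equations of degree at most $k$ by $k(2k-1)^{m-1}$. Our set therefore has at most $4\cdot7^{14}$ connected components. The solutions with all $y_{ij}>0$ form a union of components. By Theorem~\ref{thm:main}, the distances are constant on each of these.
\end{proof}

\end{document}
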